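\documentclass[a4paper,11pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title[Euler flows near any prescribed motion]{Classical Euler flows near any prescribed motion: steering by a travelling cat's eye}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the limits of classical, unforced solutions of the two-dimensional Euler equations whose vorticities stay bounded in $L^1$. On the torus, every smooth divergence-free motion with zero mean is shown to be such a limit, and the classical solutions are dense in $C([0,T];L^p)$ exactly when $p<2$. The force that sustains the motion is supplied by a single vortex pair, which can be turned through any angle by a vortex lingering at a saddle point of its cat's eye.
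\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the set of limits of classical two-dimensional flows of a perfect fluid. Smooth data give smooth solutions for all time \cite{MB}, and a sequence of such solutions with vorticities bounded in $L^q$, $q>1$, accumulates only at weak solutions. The borderline case $q=1$, which contains vortex sheets and point vortices, was singled out by DiPerna and Majda \cite{DM}. The velocities are then compact in $L^p$ for $p<2$. This does not suffice for the quadratic term, and the question is whether the limit solves the equations all the same. Delort \cite{Delort} proved that it does when the energy is bounded and the vorticity has one sign. Schochet \cite{Schochet95,Schochet96} recast the argument in terms of the vorticity and applied it to point vortices; for quantitative mean-field limits, see \cite{Serfaty}. With no assumption on sign or energy, Poupaud \cite{Poupaud} showed that the equations survive up to a defect term, caused by concentration of vorticity. To our knowledge it was not known whether this defect can make a smooth limit violate the equations, let alone which defects occur.

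Weak solutions are known to be very flexible. Convex integration places them weakly close to any motion that respects the conservation of momentum \cite{DLS,IO}. Non-uniqueness has been reached with integrable vorticity \cite{BCK}, and very recently from radial vorticity in every $L^q$, $q<\infty$ \cite{Coiculescu}. None of these results provides classical solutions near a given motion. Closer in spirit is the work of Shnirelman \cite{Shnirelman}, who connected different flows of equal energy and momentum with the help of a small external force. There the problem is to do without the force.

We solve both problems in the topology of $L^p$, $p<2$. Theorem~\ref{thm:main} states that \emph{every} smooth motion of zero mean on the torus is a limit, uniformly in time, of classical unforced flows with vorticities bounded in $L^1$. Up to an additive constant, the approximating vorticity is positive except in one small vortex. The strength $\Gamma$ of that vortex need only satisfy $\Gamma^2>16\sup_t\|f\|_{L^1}$, where $f$ is the force that the motion would require, and Proposition~\ref{prop:optimal} shows that this quadratic law cannot be improved. It follows that classical solutions are dense in $C([0,T];L^p)$ if and only if $p<2$, and that an arbitrarily weak negative vortex can carry any flow close to any other (Corollary~\ref{cor:dense}). Our flows are bounded in weak-$L^2$, but we obtain no bound in $L^2$. The finite-energy forms of the two problems are thus not decided here.

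The mechanism has a parallel in the description of critical layers by Ehrnstr\"om, Escher and Villari \cite{EEV}. In the frame of a travelling wave the particle paths are level curves of a Hamiltonian, and its centres and saddles mark the fluid that is carried along with the wave. In one of their two scenarios \cite[Theorem~5.2~ii.b)]{EEV} a flat streamline cuts through the critical layer, with the saddle points lying on it. A similar picture arises with a vortex pair as the wave, and we give the particle a circulation of its own. The flat streamline and its saddles persist exactly (Theorem~\ref{thm:portrait}). A vortex arriving close to this streamline travels with the pair for a long time, and meanwhile makes it turn. A small and fast pair can therefore be made to visit other vortices in any order, displacing each of them slightly at every visit. The whole itinerary is encoded in its initial direction.

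Several other ingredients have precedents. The scattering of a pair by a third vortex is classical \cite{Aref}, and chaotic scattering of pairs was observed in \cite{EA}. That a chaotic fast subsystem can drive slow variables along concatenations of averaged flows is an idea of Gelfreich and Turaev \cite{GT}, developed in \cite{BG}. Dorsz and Glass \cite{DG} steer point vortices by one rapidly moving vortex, whose path is imposed from outside. Fast dipoles serve as carriers of momentum in \cite{BCK}.

The paper is arranged as follows. Section~\ref{sec:prel} fixes the equations and passes from point vortices to smooth flows. In Section~\ref{sec:forced} a forced flow is replaced by point vortices that are pushed two at a time. Section~\ref{sec:portrait} contains the phase portrait, and Section~\ref{sec:steering} uses it to make a free pair do the pushing. The main results are collected in Section~\ref{sec:limits}.

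\section{Preliminaries}\label{sec:prel}
We identify $\R^2$ with $\C$, and put $\Lambda:=\Z+i\Z$ and $\T:=\C/\Lambda$. A \emph{motion} is a smooth field $u$ on $[0,T]\times\T$ which is divergence-free and has zero mean at each time. Given any smooth pressure $P$, a motion satisfies
\begin{equation}\label{eq:euler}
u_t+(u\cdot\nabla)u+\nabla P=f
\end{equation}
for some smooth \emph{force} $f$ of zero mean. It is a \emph{classical flow} if one can take $f=0$.

Let $G$ be an even solution of $-\Delta G=2\pi(\delta_0-1)$ on $\T$, and let $K:=-i\nabla G$. This kernel is odd, and
\[
K(z)=\frac{i}{\bar z}+K_0(z),
\]
where $K_0$ is smooth and odd near the origin. If $\omega:=\curl u$ is the \emph{vorticity} and $m$ is any constant, then $u=K*\rho$ with $\rho:=\omega/2\pi+m$. The classical flows are those for which $\rho$ is transported by $u$, and every smooth initial $\rho$ generates one \cite{MB}. We shall often use that
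\begin{equation}\label{eq:translate}
\lim_{\zeta\to0}\|K(\cdot+\zeta)-K\|_{L^p}=0,\qquad 1\le p<2.
\end{equation}

\subsection*{Point vortices}
Vortices of real \emph{strengths} $\gamma_j$ at points $z_j\in\C$, distinct modulo $\Lambda$, move according to
\begin{equation}\label{eq:pv}
\dot z_j=v_j(z):=\sum_{k\ne j}\gamma_kK(z_j-z_k).
\end{equation}
The points of $z_j+\Lambda$ are the \emph{lifts} of the $j$th vortex. One has $\sum_j\gamma_jv_j=0$, and the energy $\mathcal H(z):=\sum_{j<k}\gamma_j\gamma_kG(z_j-z_k)$ is conserved. The following is the localization theorem of Marchioro and Pulvirenti \cite{MP}. We include a proof for the torus, using higher moments as in \cite{ISG}.

\begin{prop}[Smoothing]\label{prop:smooth}
Let $z$ be a collision-free solution of \eqref{eq:pv} on $[0,T]$, and let $p<2$ and $\delta>0$. There is a classical flow $u=K*\sum_j\gamma_j\rho_j$, where each $\rho_j(t)$ is a smooth probability density, such that
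\[
\sup_{0\le t\le T}\Big\|u(t)-\sum_j\gamma_jK(\cdot-z_j(t))\Big\|_{L^p}<\delta .
\]
\end{prop}

\begin{proof}
Let $\rho_j(0)$ be supported in the disc of radius $\ell$ about $z_j(0)$, with $\rho_j(0)\le C\ell^{-2}$, and transport these densities by the classical flow that they generate. Fix $R_0<1/8$ smaller than a quarter of the least distance between the vortices. We argue for as long as each $\rho_j$ is supported within $R_0$ of $z_j(t)$. In coordinates $x$ centred at $z_j(t)$, the particles of $\rho_j$ satisfy
\[
\dot x=\gamma_j\int\frac{i(x-y)}{|x-y|^2}\rho_j(y)\,dy+\OO(|x|+M_1),\qquad M_q:=\sum_k\int|x|^q\rho_k\,dx,
\]
where each density is taken in its own coordinates. The function $k(x,y):=x\cdot i(x-y)/|x-y|^2$ is antisymmetric, and $|k|\le\min(|x|,|y|)/|x-y|$. The self-interaction of $\rho_j$ contributes
\[
\frac{q\gamma_j}{2}\iint\big(|x|^{q-2}-|y|^{q-2}\big)k(x,y)\rho_j(x)\rho_j(y)\,dx\,dy
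\]
to $\dot M_q$. This vanishes for $q=2$ and is $\OO(M_1M_2)$ for $q=5$. Hence $\dot M_2\le CM_2$ and $\dot M_5\le C(M_5+M_1M_2)$, so that
\[
M_1\le C\ell,\qquad M_2\le C\ell^2,\qquad M_5\le C\ell^3 .
\]

Consider a particle with $|x|=R$. The region $|y|\le R/2$ contributes at most $CM_1/R^2$ to $\dot R$. The remaining region carries mass at most $CM_5/R^5$ with density at most $C\ell^{-2}$, so it contributes at most $C(\ell^{-2}M_5/R^5)^{1/2}$. Therefore $\dot R\le CR$ whenever $R\ge\ell^{1/7}$. For small $\ell$ the supports thus stay within $C\ell^{1/7}<R_0$ of the vortices on all of $[0,T]$, and \eqref{eq:translate} concludes the proof.
\end{proof}

\section{Forced flows and their point-vortex approximations}\label{sec:forced}
Let $u$ be a motion with force $f$, and choose $m$ so large that $\rho=\omega/2\pi+m$ is positive on $[0,T]\times\T$. We shall represent $\rho$ by positive vortices $z_0,\dots,z_N$. The vortex $z_0$ plays a special role, and is called the \emph{hub}.

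A \emph{chord} is a pair $s=(j,\nu)$ with $1\le j\le N$ and $\nu\in\Lambda$. Its vector is
\[
\sigma_s(z):=z_j+\nu-z_0 .
\]
The chord is \emph{free} at $z$ if the segment $[z_0,z_j+\nu]$ contains no lift of a vortex apart from its two endpoints. This is an open condition. Let $B_1,\dots,B_5$ be the closed unit discs about the points $20e^{2\pi iq/5}$, $q=1,\dots,5$. For every $j$, each disc contains the vector of some chord $(j,\nu)$. Vectors in different discs are never parallel. A configuration of distinct vortices is \emph{good} if, for every $j$, at least four of the discs contain the vector of a free chord $(j,\nu)$.

\begin{prop}[Discretization]\label{prop:discrete}
Let $p<2$ and $\delta>0$. There are strengths $\gamma_0,\dots,\gamma_N>0$ with sum $m$, and a smooth path $Z\colon[0,T]\to\C^{N+1}$ of good configurations, such that
\begin{equation}\label{eq:close}
\sup_t\Big\|\sum_j\gamma_jK(\cdot-Z_j(t))-u(t)\Big\|_{L^p}<\delta,
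\end{equation}
and such that the quantities $F_j:=\gamma_j(\dot Z_j-v_j(Z))$ satisfy
\begin{equation}\label{eq:forces}
\sum_jF_j=0,\qquad \sup_t\sum_j|F_j|<\frac1{2\pi}\sup_t\|f(t)\|_{L^1}+\delta .
\end{equation}
\end{prop}

\begin{proof}
Since $\curl f=\Div(-if)$, the curl of \eqref{eq:euler} reads
\[
\rho_t+\Div(\rho w)=0,\qquad w:=u+\frac{if}{2\pi\rho}.
\]
Let $\Phi_t$ be the flow of $w$. Divide $\T$ into $N+1=n^2$ equal squares $Q_j$ with centres $x_j$, and put
\[
\gamma_j:=\int_{Q_j}\rho(0)\,dx\le Cn^{-2},\qquad Y_j(t):=\Phi_t(x_j).
\]
The set $\Phi_t(Q_j)$ has diameter at most $C/n$ and $\rho(t)$-mass $\gamma_j$. By \eqref{eq:translate}, the path $Y$ thus satisfies \eqref{eq:close} for large $n$.

The points $Y_j$ are at least $c/n$ apart, so those within a distance $R$ of $Y_j$ contribute at most $CR$ to $v_j(Y)$. The same bound holds for the corresponding part of $K*\rho$. Outside that disc we have a Riemann sum. Hence $v_j(Y)-u(Y_j)\to0$ as $n\to\infty$, uniformly in $j$ and $t$, and
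\[
\dot Y_j-v_j(Y)=\frac{if}{2\pi\rho}(t,Y_j)+o(1).
\]
It follows that, uniformly in $t$,
\[
\sum_j\gamma_j|\dot Y_j-v_j(Y)|\to\frac{\|f(t)\|_{L^1}}{2\pi},\qquad \sum_j\gamma_j\dot Y_j\to\frac{i}{2\pi}\int f\,dx=0 .
\]
Now set
\[
Z_j(t):=Y_j(t)-\frac1m\sum_k\gamma_k\big(Y_k(t)-Y_k(0)\big)+\zeta_j
\]
with constants $\zeta_j\in\C$. Then $\sum_jF_j=0$. If $n$ is large and $\zeta$ is then taken small, both \eqref{eq:close} and \eqref{eq:forces} hold.

It remains to make the configurations good. A chord $(j,\nu)$ that is not free is either
\begin{itemize}
\item[a)] parallel to a nonzero vector of $\Lambda$, when it is blocked by a lift of $z_0$ or $z_j$; or
\item[b)] passing through a lift of some $z_k$ with $k\ne0,j$.
\end{itemize}
A configuration that is not good has two such chords with the same $j$, and they are not parallel. If both are of type a), then $z_j-z_0$ belongs to a countable set. If one is of each type, then $z_j-z_0$ lies on one of countably many lines, and so does $z_k$ once $z_0$ and $z_j$ are given. If both are of type b), then, given $z_0$ and $z_j$, either two further vortices each lie on one of countably many lines, or one further vortex belongs to a countable set. These configurations thus lie in a countable union of submanifolds of real codimension two. The shifts $\zeta$ for which the path meets that union form a null set, and we choose $\zeta$ outside it.
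\end{proof}

\subsection*{Pushing along chords}
Fix $\Gamma>0$. To a chord $s=(j,\nu)$ we associate the vector field $V^s$ with components
\begin{equation}\label{eq:Vs}
V^s_j:=v_j+\frac{i\Gamma^2}{\gamma_j\overline{\sigma_s}},\qquad
V^s_0:=v_0-\frac{i\Gamma^2}{\gamma_0\overline{\sigma_s}},\qquad
V^s_k:=v_k\quad(k\ne0,j).
\end{equation}
The next result is an instance of the relaxation principle of control theory \cite{Filippov}.

\begin{prop}[Switching]\label{prop:switch}
Let $Z$ be as in Proposition~\ref{prop:discrete}, and suppose that $\Gamma^2>100\sup_t\sum_j|F_j|$. For every $\delta>0$ there are times $0=t_0<\dots<t_M$ with $t_M>T$, chords $s_1,\dots,s_M$, and a continuous path $y$ of configurations of distinct vortices, such that $|y-Z|<\delta$ on $[0,T]$ and
\[
\dot y=V^{s_l}(y),\qquad s_l\text{ is free at }y,\qquad |\sigma_{s_l}(y)|\ge18\qquad\text{on }[t_{l-1},t_l].
\]
\end{prop}

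\begin{proof}
Fix $t$ and $j\ge1$, and take four free chords $(j,\nu)$ with vectors in different discs. The four numbers $i/\overline{\sigma_s}$ have modulus at least $1/21$, and their consecutive arguments differ by less than $150^\circ$. Their convex hull therefore contains the disc about the origin of radius $\cos(75^\circ)/21>1/100$.

Choose $a_j>100|F_j|/\Gamma^2$ with $a_1+\dots+a_N=1$. Then $F_j$ is a combination of the four numbers $i\Gamma^2/\overline{\sigma_s}$ with nonnegative weights of sum $a_j$. As $F_0=-\sum_{j\ge1}F_j$, the velocity $\dot Z(t)$ is a convex combination of the $4N$ vectors $V^s(Z(t))$.

The inequalities used are strict, so the same chords serve at nearby times. By compactness, $[0,T]$ is a finite union of intervals on each of which one set of chords serves. These chords are free in a fixed neighbourhood of the corresponding arc of $Z$. Cut the intervals into steps of length at most $\tau$. During each step follow the fields $V^s$ one after another, for fractions of the step equal to the weights at its beginning. When started on $Z$, this misses the value of $Z$ at the end of the step by $\OO(\tau^2)$. The fields are Lipschitz continuous near $Z$, so the path with $y(0)=Z(0)$ satisfies $|y-Z|=\OO(\tau)$ by Gr\"onwall's lemma. Take $\tau$ small, and prolong the last stage slightly beyond $T$.
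\end{proof}

\section{The phase portrait of a travelling pair}\label{sec:portrait}
In this section three vortices $z_+$, $z_-$ and $z_*$, of strengths $\Gamma$, $-\Gamma$ and $\gamma>0$, move in the plane. The kernel is thus $i/\bar z$. We absorb $\Gamma$ into the time, and put $\kappa:=\gamma/\Gamma$. With $z_c:=(z_++z_-)/2$, the \emph{travelling variables} $(r,\theta,\xi,\eta)$ are defined by
\begin{equation}\label{eq:frame}
z_+-z_-=ire^{i\theta},\qquad z_*-z_c=(\xi+i\eta)e^{i\theta}.
\end{equation}
An isolated pair has constant width $r$ and moves in the direction $e^{i\theta}$ with speed $1/r$. The third vortex is a distance $\xi$ ahead of the pair and a distance $\eta$ to its left. Let
\[
W:=(\xi+i\eta)^2+r^2/4 .
\]

\begin{prop}[Reduced Hamiltonian system]\label{prop:reduced}
In the travelling variables,
\begin{equation}\label{eq:reduced}
\begin{aligned}
\dot r&=-\frac{2\kappa r\xi\eta}{|W|^2}, &\qquad \dot\xi&=-\frac1r+\frac{(r+2\kappa\eta)\re W-2\kappa\xi^2\eta}{|W|^2},\\
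\dot\theta&=\frac{\kappa\re W}{|W|^2}, & \dot\eta&=\frac{2\xi\eta(r+\kappa\eta)}{|W|^2}.
\end{aligned}
\end{equation}
The quantities
\[
L:=r^2+2\kappa r\eta\qquad\text{and}\qquad h:=\log r+\kappa\log\frac{|z_*-z_-|}{|z_*-z_+|}
\]
are conserved, and
\begin{equation}\label{eq:turning}
\frac L\kappa\,\dot\theta=1+\frac{d}{dt}(r\xi)+\frac{4\kappa r\xi^2\eta}{|W|^2}.
\end{equation}
\end{prop}

\begin{proof}
By rotation invariance we may compute at an instant when $\theta=0$. With $X:=\xi+i\eta$, the equations of motion give
\[
\dot z_*=\frac r{\overline W},\qquad \dot z_+-\dot z_-=-\frac{\kappa r}{\overline W},\qquad \dot z_c=\frac1r-\frac{i\kappa\overline X}{\overline W}.
\]
Since $\dot z_+-\dot z_-=i\dot r-r\dot\theta$ and $\dot X=\dot z_*-\dot z_c-i\dot\theta X$, we obtain \eqref{eq:reduced}. The function $h$ is the energy of the three vortices, and $\dot L=0$ is read off from \eqref{eq:reduced}. Finally, $r\dot\xi=-1+L\dot\theta/\kappa+\xi\dot r$, which is \eqref{eq:turning}.
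\end{proof}

On a positive level of $L$ the width $r$ is a function of $\eta$, so the orbits lie on the level curves of $h$ in the $(\xi,\eta)$-plane. For $L=1$ and $\kappa\to0$, the function $h/\kappa$ tends to the stream function of the pair in its own frame.

When $1/2\le r\le2$, $\eta$ is bounded and $|\xi|$ is large, we have
\begin{equation}\label{eq:far}
\dot\xi=-1/r+\OO(\xi^{-2}),\qquad \dot\theta=\OO(\xi^{-2}),\qquad \dot r,\ \dot\eta=\OO(|\xi|^{-3}).
\end{equation}
For $\beta\ge0$ and large $\xi$, the implicit function theorem solves the equations
\begin{equation}\label{eq:level}
h=0,\qquad L=1+2\kappa\beta
\end{equation}
for $(r,\eta)$ near $(1,\beta)$, as a smooth function of $(1/\xi,\beta)$. This curve is the incoming part of an orbit, which we call the orbit with \emph{impact parameter} $\beta$.

\begin{thm}[Phase portrait]\label{thm:portrait}
The following hold for every $\kappa>0$.
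\begin{itemize}
\item[i.] On the level $L=1$ the line $\eta=0$ is invariant, and it carries two saddle points, at $\xi=\pm\sqrt3/2$. The orbit with $\beta=0$ follows this flat streamline and converges to the front saddle.
\item[ii.] For $\beta>0$ the orbit is free of collisions, crosses $\xi=0$ transversally, and is symmetric about that line. In particular, $(r,\xi,\eta)\to(1,-\infty,\beta)$ as $t\to\infty$.
\item[iii.] The deflection $\Theta(\beta):=\int_\R\dot\theta\,dt$ is continuous for $\beta>0$, and $\Theta(\beta)\to\infty$ as $\beta\to0$.
\end{itemize}
\end{thm}

\begin{proof}
i) On $\eta=0$ we have $\dot\eta=0$, $r=1$ and $\dot\xi=-1+(\xi^2+1/4)^{-1}$. At $\xi=\pm\sqrt3/2$ the linearization is triangular, with diagonal entries $\mp\sqrt3$ and $\pm\sqrt3$.

\smallskip
ii) As long as $\xi>0$, the width $r$ decreases strictly from $1$, while $\eta$ increases from $\beta$. By \eqref{eq:level},
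\[
|z_*-z_-|^2-|z_*-z_+|^2=2r\eta=\frac{L-r^2}{\kappa}\ge2\beta,\qquad \frac{|z_*-z_-|}{|z_*-z_+|}=r^{-1/\kappa},
\]
whence
\[
|z_*-z_+|^2=\frac{L-r^2}{\kappa\,(r^{-2/\kappa}-1)} .
\]
If $r$ tended to zero, so would $|z_*-z_+|$, and then also $|z_*-z_-|$. This contradicts the first relation. From any given time on, and while $\xi>0$, all three distances are therefore bounded above and below.

Suppose that $\xi$ remains positive for all time. Since $r$ is monotone, the limit set of the orbit is a nonempty invariant subset of $\{\xi=0,\ \eta\ge\beta\}$. But there $W=r^2/4-\eta^2$ and
\[
\dot\xi=-\frac1r+\frac{r+2\kappa\eta}{W},
\]
which is negative if $W<0$, and at least $3/r$ if $W>0$. No such invariant set exists. The orbit thus reaches $\xi=0$, and does so transversally. The rest follows from the invariance of the equations for $(r,\xi,\eta)$ under $(\xi,t)\mapsto(-\xi,-t)$.

\smallskip
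iii) Let $\beta$ range over a bounded interval, and fix a large $R$. By \eqref{eq:far}, the incoming part with $\xi\ge R$ and its mirror image contribute $\OO(1/R)$ to $\Theta$, and this contribution is continuous in $\beta$. The part in between takes a time $2\tau(\beta)$. By transversality, both $\tau$ and the contribution of this part are continuous for $\beta>0$. According to \eqref{eq:turning}, that contribution is at least
\[
\frac{2\kappa}{L}\big(\tau(\beta)-R\big).
\]
The orbit with $\beta=0$ never reaches $\xi=0$, so $\tau(\beta)\to\infty$ as $\beta\to0$.
\end{proof}

\section{Deflections and flights}\label{sec:steering}
We return to the torus, and fix the path $y$ of Proposition~\ref{prop:switch}. To the vortices $z=(z_0,\dots,z_N)$ we add a pair $z_\pm$ of strengths $\pm\Gamma$. With $D:=z_+-z_-$, and with $v_k$ and $\mathcal H$ referring to $z$ alone, the system \eqref{eq:pv} becomes
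\begin{equation}\label{eq:full}
\begin{aligned}
\dot z_k&=v_k(z)+\Gamma\big(K(z_k-z_+)-K(z_k-z_-)\big),\\
\dot D&=\sum_k\gamma_k\big(K(z_+-z_k)-K(z_--z_k)\big),\\
\dot z_c&=-\Gamma K(D)+\tfrac12\sum_k\gamma_k\big(K(z_+-z_k)+K(z_--z_k)\big).
\end{aligned}
\end{equation}
It conserves the energy
\begin{equation}\label{eq:energy}
\mathcal H(z)-\Gamma^2G(D)+\Gamma\sum_k\gamma_k\big(G(z_+-z_k)-G(z_--z_k)\big).
\end{equation}

Fix $\varrho\in(0,1/2)$ so small that, within a distance $2\varrho$ of each arc $y([t_{l-1},t_l])$, the vortices are distinct and $s_l$ is free. The width of the pair will be of the order of a small parameter $\eps$, and we put
\[
d:=\eps^{1/3}.
\]
The symbols $o$ and $\OO$ refer to $\eps\to0$. They are uniform over starting states in which $z$ lies within $2\varrho$ of the path $y$ and $r/\eps$ lies in a fixed compact subset of $(0,\infty)$. The increment of a quantity $q$ is written $[q]$.

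Let $\Theta_j$ be the deflection for $\kappa=\gamma_j/\Gamma$. By Theorem~\ref{thm:portrait} there is $\beta_0\in(0,1)$ such that
\begin{equation}\label{eq:beta}
\Theta_j(\beta_0)>\Theta_j(1)+5\pi,\qquad j=0,\dots,N .
\end{equation}
Relative to any lift $z_*$ of a vortex we use the variables \eqref{eq:frame}. The pair \emph{arrives} at $z_*$ if $\xi=d$ and $\beta_0\le\eta/r\le1$. It \emph{departs} from $z_*$ if $\xi=-d$ and $|\eta|\le d$.

\begin{lemma}[Deflection]\label{lem:deflect}
Suppose that the pair arrives at a lift $z_*$ of $z_j$, with $\eta/r=\beta$. For small $\eps$ it departs from $z_*$ after a time $o(\eps)$, which depends continuously on the state at arrival. In the meantime there is no collision and $r=\OO(\eps)$. Moreover,
\[
[\theta]=\Theta_j(\beta)+o(1),\quad [r]=o(\eps),\quad [\gamma_jz_j+\Gamma D]=o(\eps),\quad [z_k]=o(\eps)\ \ (k\ne j).
\]
\end{lemma}

\begin{proof}
While the pair is within $2d$ of $z_*$, the velocities of $z_+$, $z_-$ and $z_*$ differ from the planar ones by the common term $v_j(z)$ and by errors $\OO(r+|z_*-z_c|)$. The error in $\dot D$ is $\OO(r)$. Measure lengths in units of the width $r_0$ at arrival, and time in units of $r_0^2/\Gamma$. Then \eqref{eq:reduced} holds with errors $\OO(\eps^2(1+|\xi|))$, as long as $r$ and $\eta$ stay bounded. Initially $r=1$, $\eta=\beta$, and $\xi=d/r_0$ is of the order $\eps^{-2/3}$.

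Fix a large $R$. By \eqref{eq:far}, $\xi$ decreases to $R$ in a time $\OO(\eps^{-2/3})$, over which the errors integrate to $\OO(\eps^{2/3})$. On this stretch $(r,\eta,\theta)$ changes by $\OO(1/R)+o(1)$, while $h$ and $L$ change by $o(1)$. Initially $h=o(1)$ and $L=1+2\kappa\beta$. At $\xi=R$ the state is therefore within $o(1)$ of the orbit with impact parameter $\beta$.

That orbit reaches its mirror point on $\xi=-R$ without collisions, in a time that is bounded for $\beta\in[\beta_0,1]$. The solution follows it up to $o(1)$. The first argument then applies again, until $\xi$ crosses $-d/r_0$ transversally. At that moment $r=1+o(1)$ and $\eta=\beta+o(1)$, by the near conservation of $h$ and $L$, and
\[
[\theta]=\Theta_j(\beta)+\OO(1/R)+o(1).
\]
Since $R$ is arbitrary, this proves the statements about the pair.

In the original units the passage takes a time $\OO(\eps d)=o(\eps)$. As $K$ is odd, the singular terms cancel in the derivative of $\gamma_jz_j+\Gamma D$. This derivative is thus bounded, as are the $\dot z_k$ with $k\neq j$. In particular $z$ moves only by $\OO(\eps)$, which justifies the uniform bounds used above.
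\end{proof}

\begin{lemma}[Flight]\label{lem:flight}
There is $\alpha\in(0,\pi/2)$ with the following property. Let $z$ lie within $2\varrho$ of $y([t_{l-1},t_l])$, and let $z_*$ and $z_{**}=z_*+\sigma$ be the endpoints of the chord $s_l$, in either order. Suppose that the pair departs from $z_*$ with $\theta=\arg\sigma+\varphi$, where $|\varphi|\le\alpha$. For small $\eps$ it then reaches the position $\xi=d$ relative to $z_{**}$, without collisions, after a time that depends continuously on the state at departure. At that moment
\[
\eta=-|\sigma|\sin\varphi+o(1),
\]
and
\[
[t]=\frac{r|\sigma|\cos\varphi}{\Gamma}+o(\eps),\qquad [D]=o(\eps),\qquad [z_k]=v_k(z)[t]+o(\eps).
\]
\end{lemma}

\begin{proof}
By compactness, we can choose $\alpha$ so that every segment from $z_*$ with direction $\arg\sigma+\varphi$ and length $|\sigma|\cos\varphi$ keeps a fixed distance from all lifts other than $z_*$ and $z_{**}$. As long as $z_c$ is at least $d/2$ away from every lift, \eqref{eq:full} gives
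\[
\dot D=\OO(rd^{-2}),\qquad \dot z_c=\frac{\Gamma}{r}e^{i\theta}+\OO(d^{-1}),\qquad \dot z_k=v_k(z)+\OO(rd^{-2}).
\]
Over a time $\OO(\eps)$, the vector $D$ thus changes by $\OO(\eps^{4/3})$, the centre $z_c$ follows a straight line up to $o(1)$, and $[z_k]=v_k[t]+\OO(\eps^{4/3})$. Relative to either $z_*$ or $z_{**}$ we also have
\[
\dot\xi=-\Gamma/r+\OO(d^{-2})<0 .
\]
Hence $z_c$ stays at least $d$ away from $z_*$, and likewise from $z_{**}$ until the section $\xi=d$ is reached. It stays away from the other lifts by the choice of $\alpha$. The estimates therefore persist up to the section, which is crossed transversally. Since $z_{**}-z_c=|\sigma|e^{i(\theta-\varphi)}+o(1)$ at departure, the formulas for $\eta$ and $[t]$ follow.
\end{proof}

\subsection*{The itinerary}
The pair will now shuttle between the hub and the far ends of the chords. Only continuity is needed to keep it on course.

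\begin{prop}[Steering]\label{prop:steer}
For every $\delta>0$ there is a collision-free solution of \eqref{eq:full} on $[0,T]$ such that $|z(t)-y(t)|<\delta$ and $|D(t)|<\delta$ for all $t$.
\end{prop}

\begin{proof}
Consider the initial states
\[
z=y(0),\qquad r=\eps,\qquad \theta=\theta_0,\qquad z_c=z_0+de^{i\theta_0},\qquad \theta_0\in[0,4\pi].
\]
In each of them the pair departs from the hub. At any arrival or departure with $r$ of the order $\eps$, the last term of \eqref{eq:energy} is $\OO(\eps/d)$. Conservation of energy then yields
\begin{equation}\label{eq:width}
r=\eps\lambda(z)(1+o(1)),\qquad \lambda(z):=\exp\frac{\mathcal H(y(0))-\mathcal H(z)}{\Gamma^2}.
\end{equation}
Thus $r/\eps$ stays in a fixed compact set, however many flights take place, provided that $z$ stays near $y$.

Call a compact interval $I$ of initial angles \emph{sweeping at $z_*$} if there is a continuous function $\tau$ on $I$ such that
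\begin{itemize}
\item each solution with $\theta_0\in I$ exists on $[0,\tau(\theta_0)]$, and the pair departs from $z_*$ at the time $\tau(\theta_0)$;
\item the continuous real-valued function $\theta_0\mapsto\theta(\tau(\theta_0))$ has oscillation at least $4\pi$ on $I$.
\end{itemize}
The interval $[0,4\pi]$ is sweeping at the hub, with $\tau=0$.

\smallskip
\emph{One leg.} Let $I$ be sweeping at an endpoint $z_*$ of $s_l$. Suppose that all its configurations $z(\tau)$ lie within $2\varrho$ of one point of $y([t_{l-1},t_l])$. We claim that a subinterval is sweeping at the other endpoint $z_{**}=z_*+\sigma$.

Since $|\sigma|\ge16$ and $\sigma$ varies by at most $4$, the argument of $\sigma$ varies by less than $\pi/2$ over $I$. The angle $\varphi=\theta-\arg\sigma$ therefore has oscillation at least $3\pi$. Hence there is a subinterval on which $\varphi$, after subtraction of a fixed multiple of $2\pi$, has range exactly $[-\alpha,\alpha]$. Apply Lemma~\ref{lem:flight} there. At the end of the flight, $\eta$ takes values of both signs that are bounded away from zero, while $r=\OO(\eps)$. On a smaller interval the continuous function $\eta/r$ thus has range exactly $[\beta_0,1]$.

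On this interval the pair arrives at $z_{**}$. Moreover $\eta=\OO(\eps)$, so $\varphi=o(1)$, and throughout the flight
\begin{equation}\label{eq:direction}
D=\frac{ir\sigma}{|\sigma|}+o(\eps),\qquad [t]=\frac{r|\sigma|}{\Gamma}+o(\eps).
\end{equation}
If $z_{**}$ is a lift of $z_j$, then by Lemma~\ref{lem:deflect} the pair departs from it with
\[
\theta=\arg\sigma+\Theta_j(\eta/r)+o(1),
\]
up to the same multiple of $2\pi$, where $\eta/r$ is the value at arrival. By \eqref{eq:beta}, this has oscillation at least $4\pi$. The claim follows.

\smallskip
\emph{One round trip.} Two legs take the pair from the hub along $s=(j,\nu)$ and back, ending with a new departure from the hub. Let $\hat z$ be the configuration obtained from $z$ on replacing $z_0$ by $z_0+\Gamma D/\gamma_0$. Then $\hat z=z+\OO(\eps)$, and a deflection at the hub changes $\hat z$ only by $o(\eps)$.

Write $\sigma=\sigma_s(z)$ and $D_s:=ir\sigma/|\sigma|$. By \eqref{eq:direction}, $D$ equals $D_s+o(\eps)$ on the way out and $-D_s+o(\eps)$ on the way back. The two lemmas show that, over the round trip and up to errors $o(\eps)$,
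\begin{gather*}
[t]=\frac{2r|\sigma|}{\Gamma},\qquad [\hat z_k]=v_k[t]\quad(k\ne0,j),\\
[\hat z_j]=v_j[t]+\frac{2\Gamma D_s}{\gamma_j},\qquad [\hat z_0]=v_0[t]-\frac{2\Gamma D_s}{\gamma_0}.
\end{gather*}
Now $2\Gamma D_s=i\Gamma^2[t]/\bar\sigma+o(\eps)$. In view of \eqref{eq:Vs} and \eqref{eq:width}, we obtain
\begin{equation}\label{eq:scheme}
\big[(t,\hat z)\big]=\eps\,g_s(\hat z)\big(1,V^s(\hat z)\big)+o(\eps),\qquad g_s:=\frac{2|\sigma_s|\lambda}{\Gamma}>0 .
\end{equation}

\smallskip
\emph{All round trips.} Parametrize the path $(t,y(t))$ by the variable $\phi$ with $\phi(0)=0$ and $d\phi/dt=1/g_{s_l}(y)$ on $[t_{l-1},t_l]$. Put $\phi_l:=\phi(t_l)$. Then
\begin{equation}\label{eq:limit}
\frac{d}{d\phi}(t,y)=g_{s_l}(y)\big(1,V^{s_l}(y)\big),\qquad \phi_{l-1}\le\phi\le\phi_l .
\end{equation}
For the round trip with number $n=0,1,2,\dots$ we use the chord $s_l$ determined by $\phi_{l-1}\le n\eps<\phi_l$. This choice does not depend on $\theta_0$.

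Suppose that $n$ round trips have been constructed, giving nested intervals $I_0\supset\dots\supset I_n$ that are sweeping at the hub. For every $\theta_0\in I_n$, the values of $(t,\hat z)$ at the successive departures satisfy \eqref{eq:scheme}. This is Euler's scheme for \eqref{eq:limit}, with step $\eps$ and local error $o(\eps)$. The $M$ changes of chord add errors $\OO(\eps)$. By the discrete Gr\"onwall lemma, $(t,z)$ at the latest departure differs from the solution of \eqref{eq:limit} at $\phi=n\eps$ by $o(1)$, uniformly in $\theta_0$ and in $n\le\phi_M/\eps$.

For small $\eps$ this difference is less than $\varrho$. Since $z$ moves by $\OO(\eps)$ during a leg, the hypothesis for the next two legs is fulfilled, and $I_{n+1}$ can be constructed. The induction continues for as long as $n\eps<\phi_M$. Because $t_M>T$, any $\theta_0$ in the last interval gives a collision-free solution on $[0,T]$. It satisfies $|z-y|=o(1)$ and $|D|=\OO(\eps)$.
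\end{proof}

\section{Limits of classical flows}\label{sec:limits}

\begin{thm}[Every motion is a limit]\label{thm:main}
Let $u$ be a motion on $[0,T]\times\T$ with vorticity $\omega$ and force $f$. Let $m$ and $\Gamma$ be positive constants such that
\[
\omega>-2\pi m\qquad\text{and}\qquad \Gamma^2>16\sup_{0\le t\le T}\|f(t)\|_{L^1}.
\]
Then there are classical flows $u_n$ with the following properties.
\begin{itemize}
\item[i.] $u_n\to u$ in $C([0,T];L^p(\T))$ for every $1\le p<2$.
\item[ii.] At all times their vorticities have the form
\begin{equation}\label{eq:form}
\omega_n=2\pi(\rho_n^+-\rho_n^--m),\qquad \rho_n^\pm\ge0,\qquad \int\rho_n^-\,dx=\Gamma .
\end{equation}
In particular, $\|\omega_n(t)\|_{L^1}\le4\pi(m+\Gamma)$.
\end{itemize}
\end{thm}

\begin{remark}
Since $K$ belongs to weak-$L^2$, the $u_n$ are bounded in that space. The proof also gives the corresponding statement for the system \eqref{eq:pv}: one negative vortex among positive ones is enough to make every motion a mean-field limit.
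\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $p<2$ and $\delta>0$. Because $100/2\pi<16$, we may take $\delta$ so small that the path $Z$ of Proposition~\ref{prop:discrete} satisfies the hypothesis of Proposition~\ref{prop:switch}. That proposition and Proposition~\ref{prop:steer} yield a collision-free solution of \eqref{eq:full} in which $z$ is as close to $Z$, and $D$ as small, as we please. By \eqref{eq:translate} and \eqref{eq:close}, we can arrange that the field
\[
\sum_j\gamma_jK(\cdot-z_j)+\Gamma K(\cdot-z_+)-\Gamma K(\cdot-z_-)
\]
lies within $2\delta$ of $u$ in $C([0,T];L^p)$. Proposition~\ref{prop:smooth}, applied to these $N+3$ vortices, gives a classical flow within $3\delta$ of $u$. Its vorticity has the form \eqref{eq:form}, since the strengths add up to $m$ and only $z_-$ is negative. To finish, let $\delta\to0$ and $p\to2$.
\end{proof}

Let $L^p_\sigma$ denote the divergence-free fields of zero mean in $L^p(\T)$.

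\begin{cor}[Density and transfer]\label{cor:dense}
\mbox{}
\begin{itemize}
\item[i.] For $1\le p<\infty$, the classical flows are dense in $C([0,T];L^p_\sigma)$ if and only if $p<2$.
\item[ii.] Let $u^0$ and $u^1$ be smooth divergence-free fields of zero mean, let $\Gamma>0$, and let
\[
T>48\,\Gamma^{-2}\max\big(\|u^0\|_{L^2},\|u^1\|_{L^2}\big).
\]
Then there are classical flows satisfying \eqref{eq:form}, with $m$ depending only on $u^0$ and $u^1$, such that $u_n(0)\to u^0$ and $u_n(T)\to u^1$ in $L^p$ for all $p<2$.
\end{itemize}
\end{cor}

\begin{proof}
i) Motions are dense by mollification, so the theorem settles the case $p<2$. For $p\ge2$, every limit of classical flows has constant $L^2$-norm.

ii) Let $U^0$ and $U^1$ be the classical flows, defined for all real times, with data $u^0$ and $u^1$. Choose a smooth function $\chi\colon[0,T/2]\to[0,1]$ with $\chi(0)=1$ and $|\chi'|\le3/T$, which vanishes near $T/2$. Put $S(t):=\int_0^t\chi$, and
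\[
u(t):=\begin{cases}\chi(t)\,U^0(S(t)),&0\le t\le T/2,\\ \chi(T-t)\,U^1(-S(T-t)),&T/2\le t\le T.\end{cases}
\]
This motion joins $u^0$ to $u^1$. Its force is $\chi'U^0$ on the first half and $-\chi'U^1$ on the second. By conservation of energy, $\|f\|_{L^1}\le3\max_j\|u^j\|_{L^2}/T$. Its vorticity is bounded by those of $u^0$ and $u^1$, and the theorem applies.
\end{proof}

We end by showing that the negative vortex is needed, and that the force it can exert is indeed of the order $\Gamma^2$. The argument is that of Delort and Schochet \cite{Delort,Schochet95}.

\begin{prop}[Optimality]\label{prop:optimal}
Let classical flows $u_n$ satisfy \eqref{eq:form} with $\Gamma\ge0$, and suppose that they converge in $C([0,T];L^1)$ to a motion $u$ with force $f$. Then, for all $t$ and all smooth $\psi$,
\[
\Big|\int\psi\curl f(t)\,dx\Big|\le C\,\Gamma^2\|\nabla^2\psi\|_{L^\infty},
\]
where $C$ is an absolute constant. In particular, $u$ is a classical flow if $\Gamma=0$.
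\end{prop}

\begin{proof}
Put $\rho_n:=\rho_n^+-\rho_n^-$ and $\rho:=\omega/2\pi+m$. The kernel
\[
H(x,x'):=\tfrac12\big(\nabla\psi(x)-\nabla\psi(x')\big)\cdot K(x-x')
\]
is smooth off the diagonal and bounded by $C\|\nabla^2\psi\|_{L^\infty}$. We have
\[
\frac d{dt}\int\psi\rho_n=\iint H\rho_n\rho_n,\qquad \frac d{dt}\int\psi\rho=\iint H\rho\rho+\frac1{2\pi}\int\psi\curl f .
\]
The measures $\mu_n:=\rho_n^++\rho_n^-$ have mass $m+2\Gamma$, and $\rho_n\to\rho$ weakly, uniformly in $t$. If $H$ is cut off smoothly to vanish for $|x-x'|<R/2$ and left unchanged for $|x-x'|\ge R$, the double integral therefore converges.

Since $\mu_n=\rho_n+2\rho_n^-$ and $\rho$ is bounded, testing against a cut-off function gives
\[
\mu_n(B(x,R))\le2\rho_n^-(B(x,2R))+\OO(R^2)+o(1),
\]
uniformly in $x$ and $t$. Using this twice, we find
\[
\iint_{|x-x'|<R}d\mu_n\,d\mu_n\le2\int\mu_n(B(x',2R))\,\rho_n^-(x')\,dx'+\OO(R^2)+o(1)\le4\Gamma^2+\OO(R^2)+o(1).
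\]
Integrate the two identities over a time interval and subtract. Let $n\to\infty$ and then $R\to0$, and finally shrink the interval to a point.
\end{proof}

\end{document}
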